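\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{utheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\A{\mathbb A}
\newcommand\F{\mathcal F}
\newcommand\V{\mathcal V}
\newcommand\W{\mathcal W}
\newcommand\Hc{\mathcal H}
\newcommand\Ac{\mathcal A}
\newcommand\Bc{\mathcal B}
\newcommand\Rc{\mathcal R}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\GSp{\mathrm{GSp}}
\newcommand\ga{\mathfrak a}
\newcommand\gf{\mathfrak g}
\newcommand\gh{\mathfrak h}
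\newcommand\gj{\mathfrak j}
\newcommand\gl{\mathfrak l}
\newcommand\gm{\mathfrak m}
\newcommand\gn{\mathfrak n}
\newcommand\gt{\mathfrak t}
\newcommand\eps{\varepsilon}

\title[Intersection complexes as direct factors]
{Intersection complexes of Baily--Borel compactifications: a formula with one term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Morel expressed the restriction of the intersection complex of a Siegel modular variety to a boundary stratum as an alternating sum in a Grothendieck group. We show that this restriction is a direct factor of the restriction of the full direct image, and that it is cut out of Pink's formula by an inequality on Satake parameters. In regular weight this gives every local intersection Betti number in terms of cuspidal cohomology.

The underlying result holds for the Baily--Borel compactification of any Hermitian locally symmetric variety of congruence level: each cohomology sheaf of the intersection complex is a direct factor of the corresponding higher direct image.
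\end{abstract}

\maketitle
\tableofcontents

At a cusp of a modular curve, the stalk of the intersection complex is the $H^0$ of the stabilizer of the cusp. It is one of the two groups that make up the stalk of the full direct image. The same happens for every group of $\Q$-rank one, since the intersection complex is then a truncation by degree. In higher rank, truncations alternate with direct images, and there is no formal reason for the stalks of the intersection complex to inject into those of the full direct image. We prove that they do, and we identify the image.

Consider first the Siegel variety $S$ of genus $d$ and principal level $n\geq3$ over $\mathbb F_p$, where $p\nmid n\ell$. Let $j:S\to S^*$ be its Baily--Borel compactification. An algebraic representation $V$ of $\GSp_{2d}$ over $\Q$ defines a lisse $\Q_\ell$-sheaf $\F V$ on $S$. We write $IC_V$ for the intersection complex that extends $\F V$, placed in degree $0$.

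Let $i:S_r\to S^*$ be a boundary stratum of genus $r$, and put $k=d-r$. The corresponding maximal parabolic subgroup has Levi quotient $\GL_k\times\GSp_{2r}$. Let $\gn$ be the Lie algebra of its unipotent radical, and $\Gamma_k(n)\subset\GL_k(\Z)$ the principal congruence subgroup. Pink's theorem (\cite{P}, in the form \cite[2.2.1]{M1}) and the semisimplicity of the representations of $\GSp_{2r}$ give
\begin{equation}\label{eq:pink}
i^*Rj_*\F V\simeq\bigoplus_m\F(H^m)[-m],\qquad
H^m=\bigoplus_{u+v=m}H^u(\Gamma_k(n),H^v(\gn,V)).
\end{equation}
The main theorem of Morel \cite[4.2.1]{M1} computes the class of $i^*IC_V$ in the Grothendieck group. It is an alternating sum of truncated cohomology groups, indexed by the $2^{k-1}$ standard parabolic subgroups of $\GL_k$ and by double cosets.

Morel \cite{M2} and Zhu \cite{Z} applied this method to other groups. Lan and Stroh \cite{LS}, and Wu \cite{W} in abelian type, carried such boundary calculations over to nearby cycles. Over $\C$, the closest result is that of Goresky, Harder, MacPherson and Nair \cite{GHMN}. They identify the stalks of the intersection complex with \emph{weighted} cohomology groups of the linear factor of the Levi quotient, and compute them for $\Sp_4$. The relation between weighted complexes and Morel's truncations in Hodge theory is due to Nair; see Ni \cite{Ni}. As far as we know, the stalks have not previously been identified with a part of the ordinary cohomology in arbitrary rank.

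\medskip

Choose a prime $q\equiv1\pmod n$. The spherical Hecke algebra of $\GL_k(\Q_q)$ acts on $H^m$ and commutes with $\GSp_{2r}$. Each of its generalized eigenspaces in $H^m\otimes\C$ has Satake parameters $z_1,\dots,z_k$, normalized as in \ref{ss:hecke}. Let $H^m_+$ be the sum of the generalized eigenspaces for which
\[
|z_u|>q^{-(d+r+1)/2}\qquad\text{for all }u\in\{1,\dots,k\}.
\]

\begin{utheorem}\label{th1}
The subspace $H^m_+$ is defined over $\Q$ and does not depend on $q$. For every $m$, the natural morphism $\Hc^m(IC_V)\to R^mj_*\F V$ is a split injection of sheaves on $S^*$, and its image on $S_r$ is $\F(H^m_+)$. The morphism $i^*IC_V\to i^*Rj_*\F V$ has a left inverse, and in $D^b_c(S_r,\Q_\ell)$ we have
\[
i^*IC_V\simeq\bigoplus_m\F(H^m_+)[-m].
\]
\end{utheorem}

So the alternating sum collapses to a direct factor of a single term, and the virtual equality becomes an isomorphism. Looijenga \cite{Lo} and Looijenga--Rapoport \cite{LR} already used a local Hecke operator to study these stalks. Theirs is the central one, which sees only the product $z_1\cdots z_k$.

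The splitting does not depend on the classification of Hermitian groups, and it holds for the exceptional ones as well.

\begin{utheorem}\label{th2}
Let $G$ be a connected semisimple $\Q$-group whose symmetric space $D$ is Hermitian, and $\Gamma\subset G(\Q)\cap G(\R)^0$ a neat congruence subgroup. Let $j:X=\Gamma\backslash D\to X^*$ be the Baily--Borel compactification, and $\V$ the local system defined by a complex algebraic representation of $G$. Then, for every $m$, the natural morphism
\[
\Hc^m(IC(\V))\longrightarrow R^mj_*\V
\]
is an isomorphism onto a direct factor, which has a canonical complement.
\end{utheorem}

Theorem \ref{th:sheaves} is more precise. For almost simple $G$, it defines a grading of $R^mj_*\V$ in terms of cuspidal supports. This grading splits the filtration by a one-parameter family of weighted complexes, which runs from $IC(\V)$ to $Rj_*\V$.

When the highest weight of $V$ is regular, Theorem \ref{th1} gives a closed formula with nonnegative terms for each cohomology sheaf of $i^*IC_V$ (Corollary \ref{cor:regular}). In singular weight we do not evaluate $H^*_+$ further; for trivial $V$ it contains all of $H^*(\Gamma_k(n),\Q)$. In characteristic $p$ we treat the intersection complex only, and not Morel's other weighted complexes.

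\medskip

Here is the idea of the proof. By theorems of Nair and Franke, the stalk of $IC(\V)$ is computed by the automorphic forms on the linear factor whose exponents $(\mu_1,\dots,\mu_k)$ have all their \emph{partial sums} $\leq0$. We show that all the \emph{coordinates} are then $\leq0$. The second condition is invariant under the Weyl group, so it defines a direct factor. If the implication failed, some Levi subgroup would have a residual representation with exponents of both signs in one block. We exclude this at the real place, using the classification of unitary representations with regular integral infinitesimal character. The use of that classification to rule out residues goes back to the study of Eisenstein cohomology in regular weight (\cite{Sch}, \cite{Fr}, \cite{LiS}). Here the weight is arbitrary. What replaces its regularity is that the infinitesimal character is regular for $G$, and not only for the Levi subgroup.

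Parts 1 and 2 collect the results that we quote. Part 3 proves the statement on exponents and involves no sheaves. Part 4 proves Theorem \ref{th2}, and part 5 deals with Siegel varieties.

\section{Baily--Borel compactifications and weighted complexes}

Until the proof of Theorem \ref{th2} in \ref{ss:glue}, the group $G$ is almost $\Q$-simple, of $\Q$-rank $d\geq1$, and $\V$ comes from an irreducible representation $V$. Lie algebras are taken over $\R$. A \emph{congruence subgroup} of a $\Q$-group $J$ is an arithmetic subgroup that contains $J(\Q)\cap J(\R)^0K$ for some compact open subgroup $K$ of $J(\A_f)$.

\subsection{Boundary components}\label{ss:structure}

We use the following standard facts (\cite[\S\S1--3]{BB}, \cite[ch.~III]{AMRT}).

(a) The Lie algebra $\ga$ of a maximal $\Q$-split torus has a basis $\eps_1,\dots,\eps_d$, with dual basis $(e_u)$, in which the positive roots are the $e_u\pm e_v$ ($u<v$), the $2e_u$, and possibly the $e_u$. Let $\rho$ be their half-sum, with multiplicities. Put $\varpi_k=\eps_1+\dots+\eps_k$. The standard maximal parabolic subgroups are the $P_k$ defined by the $\varpi_k$. We write $N_k$ for the unipotent radical of $P_k$, and $F_k$ for the boundary component normalized by $P_k$.

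(b) The centralizer of $\varpi_k$ is an almost direct product $L_kG^h_k$ of $\Q$-groups. Here $G_k^h$ is semisimple, and $L_kN_k$ is the largest connected $\Q$-subgroup whose real neutral component fixes $F_k$ pointwise. We call $L_k$ the \emph{linear factor}. We have $\eps_u\in\gl_k$ for $u\leq k$ and $\eps_u\in\gf^h_k$ for $u>k$. The rational roots of $L_k$ are the $e_u-e_v$ with $u\ne v$ and $u,v\leq k$. If $k'<k$, then $F_k\subset\overline F_{k'}$ and $L_{k'}\subset L_k$.

(c) Choose a Cartan involution $\theta$ equal to $-1$ on $\ga$, and a maximally split $\theta$-stable Cartan subalgebra $\gh\supset\ga$ of $\gf$. Its split part has an orthogonal basis $(\gamma_a^\vee)$ formed of coroots of real roots $\gamma_a$, which have the same length within each simple factor. The restricted roots are among
\[
\pm\gamma_a,\qquad\tfrac12(\pm\gamma_a\pm\gamma_{a'}),\qquad\pm\tfrac12\gamma_a .
\]
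There are disjoint nonempty sets $I_1,\dots,I_d$ such that $\eps_u=\sum_{a\in I_u}\gamma_a^\vee$. The split part of $\gh\cap\gl_k$ is spanned by the $\gamma_a^\vee$ with $a\in I_1\cup\dots\cup I_k$. Every restricted root of $\gl_k$ is of the form $\frac12(\gamma_a-\gamma_{a'})$.

Let $x$ be a boundary point of $X^*$. After conjugating $\Gamma$, we may assume that $x$ is the image of a point of some $F_k$. The stabilizer of that point is $\Gamma_x=\Gamma\cap L_kN_k$. Its image $\Gamma_L$ in $L=L_k$ is a congruence subgroup. By the theorems of van Est and Kostant,
\begin{equation}\label{eq:stalk}
(R^mj_*\V)_x=H^m(\Gamma_x,V)=\bigoplus_{u+v=m}H^u(\Gamma_L,H^v(\gn_k,V)).
\end{equation}

\subsection{Weighted complexes}

Let $\Phi:\widehat X\to X^*$ be the map from the reductive Borel--Serre compactification. On a stratum of $\widehat X$ of type $P$, the stalk of the direct image of $\V$ is $H^*(\gn_P,V)$. Let $\ga_P\subset\ga$ be the Lie algebra of the split centre of the Levi subgroup of $P$.

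Fix a real number $b\geq0$. Goresky, Harder and MacPherson \cite{GHM} define a complex on $\widehat X$ which retains, in this stalk, the weights $\beta$ of $\ga_P$ such that
\begin{equation}\label{eq:profile}
(\beta+\rho)(\varpi_u)\geq-b\qquad\text{whenever }\varpi_u\in\ga_P .
\end{equation}
Let $\W_b$ be its derived direct image by $\Phi$. Then $\W_0=IC(\V)$ by \cite[23.2]{GHM}, and $\W_b=Rj_*\V$ for large $b$. The $\W_b$ are the topological analogues of Morel's truncations $w_{\leq a}Rj_*$.

If $E$ is an irreducible representation of $L$, the same inequalities, imposed on $H^*(\gn_Q,E)$ for the parabolic subgroups $Q$ of $L$, define weighted cohomology groups $W_bH^*(\Gamma_L,E)$. We include the inequality for $u=k$, so these groups vanish if the central character of $E$ violates it. We extend the notation additively in $E$.

\begin{proposition}[\cite{GHMN}]\label{prop:ghmn}
Under \eqref{eq:stalk}, the map $\Hc^m(\W_b)_x\to(R^mj_*\V)_x$ is the direct sum, over $u+v=m$, of the natural maps
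\[
W_bH^u(\Gamma_L,H^v(\gn_k,V))\longrightarrow H^u(\Gamma_L,H^v(\gn_k,V)).
\]
\end{proposition}

We recall why this holds for every $b$, compatibly with the maps. The fibre $\Phi^{-1}(x)$ is the reductive Borel--Serre compactification attached to $\Gamma_L$. On it, the weighted complex is quasi-isomorphic to the complex of special differential forms with values in $C^\bullet(\gn_k,V)$ that satisfy \eqref{eq:profile}. As a complex of representations of the reductive group $L$, the complex $C^\bullet(\gn_k,V)$ is homotopy equivalent to its cohomology. The homotopies commute with all the split tori, so they respect \eqref{eq:profile} for all $b$ at once.

\section{Automorphic forms on the linear factor}

In parts 2 and 3 we fix $k$, the group $L=L_k$, and an irreducible $L$-constituent $E$ of $H^*(\gn_k,V)$.

\subsection{Exponents}\label{ss:exponents}

A standard parabolic subgroup $Q=M_QN_Q$ of $L$ corresponds to a decomposition of $\{1,\dots,k\}$ into consecutive intervals, its \emph{blocks}. The last element of a block is called an \emph{end} of $Q$. For a block $B$, put $\eps_B=\sum_{u\in B}\eps_u$ and $I_B=\bigcup_{u\in B}I_u$. The $\eps_B$ form a basis of $\ga_Q$, and so do the $\varpi_u$ for $u$ an end of $Q$. We view $\mu\in\ga_Q^*$ as a vector $(\mu_1,\dots,\mu_k)$ with a constant value $\mu_B$ on each block. Thus $\mu(\varpi_u)=\mu_1+\dots+\mu_u$. We write $e^\mu$ for the associated positive character of $M_Q(\A)$, and $\rho_Q$ for the restriction of $\rho$ to $\ga_Q$.

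Let $\Ac$ be the space of automorphic forms on $L(\Q)\backslash L(\A)$ whose generalized infinitesimal character is that of $E^*$, and on which $\exp(\R\varpi_k)$ acts as it does on $E^*$. The constant term of $f\in\Ac$ along $Q$ is a finite sum $f_Q=\sum_\mu f_{Q,\mu}$, where $f_{Q,\mu}$ is a generalized eigenvector, of eigenvalue $\mu+\rho_Q$, for left translation by $\exp\ga_Q$. Note that we normalize by the $\rho$ of $G$. We call $(Q,\mu)$ a \emph{cuspidal exponent} of $f$ if the cuspidal component of $f_{Q,\mu}$ is not zero. A nonzero automorphic form has a cuspidal exponent \cite[I.3.7]{MW2}.

Let $M$ be a standard Levi subgroup of $L$. We say that an infinitesimal character of $\gm$ is \emph{$G$-regular} if it is represented by the restriction to $\gh\cap\gl$ of a regular integral weight of $(\gf_\C,\gh_\C)$. By Kostant's theorem, the infinitesimal characters of $\gm_Q$ that occur in $e^{-\rho_Q}f_Q$ are restrictions of Weyl conjugates of the infinitesimal character of $V^*$. So they are $G$-regular. In particular the exponents are real and lie in a finite set.

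\begin{definition}
The \emph{excess} of $\mu$ is $\delta(\mu)=\sum_u\max(\mu_u,0)$. We let $\Ac_\delta$ be the space of $f\in\Ac$ all of whose cuspidal exponents have excess $\delta$. We let $\Ac^{\leq b}$ be the space of $f\in\Ac$ such that
\[
\mu_1+\dots+\mu_u\leq b
\]
for every cuspidal exponent $(Q,\mu)$ of $f$ and every end $u$ of $Q$.
\end{definition}

The space of automorphic forms on a reductive group is the direct sum of its subspaces of given cuspidal support (\cite[III.2.6 and III.3]{MW2}, \cite[1.4]{FS}). The Weyl group of $L$ permutes the coordinates, so the excess depends only on the cuspidal support. Hence
\begin{equation}\label{eq:grading}
\Ac=\bigoplus_{\delta\geq0}\Ac_\delta .
\end{equation}

\subsection{The theorems of Franke and Nair}

Suppose first that $\Gamma_L=L(\Q)\cap L(\R)^0K$. For a submodule $\Ac'$ of $\Ac$, let $\Ac'^{\,\circ}$ be the space of its $K$-invariant elements supported on $L(\Q)L(\R)^0K$, and put
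\[
h^*(\Ac')=H^*(\gl/\R\varpi_k,K_L;\Ac'^{\,\circ}\otimes E).
\]
Here and below, $K_M$ is the maximal compact subgroup of $M(\R)^0$ defined by $\theta$. Cutting off by a connected component creates no new cuspidal exponent, so $h^*(\Ac)=\bigoplus_\delta h^*(\Ac_\delta)$. For a general congruence subgroup $\Gamma_L$, we pass to a normal subgroup of the above form and take invariants.

\begin{theorem}[Franke, Nair]\label{th:FN}
For $b\geq0$ there are isomorphisms $h^*(\Ac)\simeq H^*(\Gamma_L,E)$ and $h^*(\Ac^{\leq b})\simeq W_bH^*(\Gamma_L,E)$. Under them, the inclusion $\Ac^{\leq b}\subset\Ac$ induces the natural map.
\end{theorem}

\begin{proof}
The first isomorphism is \cite[Theorem 18]{Fr}. For the second we have to check a dominance condition. All exponents have the same sum $c=\mu(\varpi_k)$, determined by $E$. If $c>b$, both sides vanish. If $c\leq b$ and $k=1$, there is no truncation. Otherwise put
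\[
\tau=(b,0,\dots,0,c-b).
\]
Then $\tau(\varpi_u)=b$ for $u<k$, and $\tau$ is dominant for $L$ because $b\geq0\geq c-b$. Add to $\tau$ a small positive multiple of the half-sum of the positive roots of $L$, and call the result $\tau'$. It is strictly dominant. On the finitely many weights and exponents involved, and for $u<k$, the conditions $\mu(\varpi_u)\leq b$ and $\mu(\varpi_u)<\tau'(\varpi_u)$ are equivalent. Here a weight $\beta$ corresponds to the exponent $\mu=-\beta-\rho$.

By Nair's theorem \cite[Theorem A]{N}, $W_bH^*(\Gamma_L,E)$ is the relative Lie algebra cohomology of Franke's weighted $L^2$-space of smooth functions with growth bounded by $\tau'$. The isomorphism comes from a quasi-isomorphism of sheaves that is the identity on the open stratum. It is therefore compatible with the maps to $H^*(\Gamma_L,E)$. Since $\tau'$ is strictly dominant, \cite[Theorems 15 and 16]{Fr} show that this cohomology is computed by the automorphic forms in that space, and that these are the forms whose exponents satisfy $\mu(\varpi_u)<\tau'(\varpi_u)$ at all ends $u<k$. Every exponent is the restriction of a cuspidal one, so this is $\Ac^{\leq b}$.
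\end{proof}

We write $H^*(\Gamma_L,E)_\delta$ for the direct factor $h^*(\Ac_\delta)$.

\section{Signs of exponents}

\subsection{Statement}

\begin{theorem}\label{th:signs}
For every $b\geq0$ we have $\Ac^{\leq b}=\bigoplus_{\delta\leq b}\Ac_\delta$.
\end{theorem}

The theorem rests on the following proposition, which is proved in \ref{ss:exchange}.

\begin{proposition}\label{prop:exchange}
Let $(Q,\mu)$ be a cuspidal exponent of $f\in\Ac$. Let $B'$, $B''$ be consecutive blocks of $Q$, in this order, with $\mu_{B'}\leq0<\mu_{B''}$. Then the pair $(Q',\mu')$ obtained by exchanging these two blocks is also a cuspidal exponent of $f$.
\end{proposition}

\begin{proof}[Proof of the theorem]
Every partial sum of $\mu$ is at most $\delta(\mu)$, so $\Ac_\delta\subset\Ac^{\leq b}$ for $\delta\leq b$. Conversely, let $(Q,\mu)$ be a cuspidal exponent of $f\in\Ac^{\leq b}$. By repeated use of the proposition, $f$ has a cuspidal exponent that is a permutation of $\mu$ and in which the positive coordinates come first. If there are any, their sum $\delta(\mu)$ is the partial sum at an end. So $\delta(\mu)\leq b$ in all cases, and we conclude by \eqref{eq:grading}.
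\end{proof}

\subsection{Unitary representations}

Let $M$ be a standard Levi subgroup of $L$, and $\sigma$ an irreducible $(\gm,K_M)$-module. We assume that the infinitesimal character of $\sigma$ is $G$-regular and that $\sigma\otimes e^{-s}$ is unitary for some $s\in\ga_M^*$. Parabolic induction is normalized.

\begin{lemma}\label{lem:unitary}
The module $\sigma$ is a subquotient of a representation induced from the twist of a tempered representation by $e^\nu$, where $\nu$ is a real linear form on the split part of $\gh\cap\gm$ such that
\[
\nu(\gamma_a^\vee)\,s_B>0\qquad\text{for every block $B$ of $M$ and every }a\in I_B .
\]
In particular $s_B\neq0$ for every $B$.
\end{lemma}

\begin{proof}
The restriction of $\sigma$ to $[\gm,\gm]$ is unitary and has the infinitesimal character of a finite-dimensional representation. By Salamanca-Riba's theorem \cite{SR}, it is a module $A_{\mathfrak q}(\lambda)$ of Vogan and Zuckerman. Let $\gj\subset\gm$ be the sum of the real Levi subalgebra of $\mathfrak q$ and the centre of $\gm$. Let $\gt$ be a maximally split $\theta$-stable Cartan subalgebra of $\gj$, with split part $\gt^s$. Let $\rho_\gj$ be the half-sum of a positive system of $(\gj_\C,\gt_\C)$ compatible with an Iwasawa decomposition of $\gj$. We view $s$ as a character of $\gm$. By \cite[Theorems 5.3 and 6.16]{VZ}:
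\begin{itemize}
\item the infinitesimal character of $\sigma$ is $\xi+\rho_\gj$, where $\xi$ is a character of $\gj_\C$ whose real part on $\gt^s$ is $s$;
\item $\sigma$ is the Langlands quotient of a representation induced from a parabolic subgroup with split component $\gt^s$, and the real part of its continuous parameter is $\nu=(s+\rho_\gj)|_{\gt^s}$.
\end{itemize}
By hypothesis, $\xi+\rho_\gj$ extends to a regular integral weight $\Lambda$ of the Cartan subalgebra $\gt\oplus(\gh\cap\gf_k^h)$ of $\gf$. An integral weight is real on $\gt^s$. So $\Lambda$ restricts to $\nu$ on $\gt^s$, and $\Lambda-\rho_\gj$ restricts to $s$.

\emph{Step 1.} Order the roots of $\gf_\C$ by their sign on $\Lambda$. Then $\Lambda$ takes values in $\Z_{\geq1}$ on the positive coroots, and it takes the value $1$ on the simple coroots of $\gj$. Hence the simple roots of $\gj$ are simple in $\gf_\C$. The Weyl group of $\gj_\C$ therefore permutes the positive roots that are not roots of $\gj$. The average of $\Lambda$ over this group is $\Lambda-\rho_\gj$. It follows that
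\[
\Lambda(\beta^\vee)\cdot(\Lambda-\rho_\gj)(\beta^\vee)>0
\]
for every root $\beta$ of $\gf_\C$ that is not a root of $\gj$. If moreover $\beta^\vee\in\gt^s$, this reads
\begin{equation}\label{eq:real}
\nu(\beta^\vee)\,s(\beta^\vee)>0 .
\end{equation}

\emph{Step 2.} We find enough such roots. After conjugation by $K_M$, the algebra $\gt$ is obtained from $\gh\cap\gm$ by Cayley transforms in mutually orthogonal real roots of $\gm$ \cite{Su}. Then $\gt^s$ is the common kernel of these roots in the split part of $\gh\cap\gm$, and the transforms fix it pointwise. We extend $\nu$ by zero on the corresponding coroots, on which $s$ also vanishes. By \ref{ss:structure}(c) these roots have the form $\alpha=\frac12(\gamma_a-\gamma_{a'})$. Since they are orthogonal, the pairs $\{a,a'\}$ are disjoint.

Let $a\in I_B$. If $a$ belongs to no pair, put $\beta=\gamma_a$. If it belongs to the pair $\{a,a'\}$, put $\beta=\frac12(\gamma_a+\gamma_{a'})$. This is a real root of $\gf$, being the reflection of $\alpha$ in $\gamma_{a'}$. In both cases $\beta^\vee$ lies in $\gt^s$ and is a positive multiple of the orthogonal projection of $\gamma_a^\vee$ to $\gt^s$. Being fixed by the Cayley transforms, $\beta^\vee$ is still a coroot for the new Cartan subalgebra. It is not a coroot of $\gm$, because $\beta(\varpi_k)>0$. So \eqref{eq:real} gives $\nu(\gamma_a^\vee)s(\gamma_a^\vee)>0$.

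\emph{Step 3.} The Killing form $\langle\ ,\ \rangle$ of $\gf$ is defined over $\Q$, so it identifies the real span of the rational characters of $M$ with $\ga_M$. Thus $s=\sum_Bc_B\langle\eps_B,\cdot\rangle$, and $c_B$ has the sign of $s_B$. For $a\in I_B$ we get $s(\gamma_a^\vee)=c_B\langle\gamma_a^\vee,\gamma_a^\vee\rangle$, which also has the sign of $s_B$.
\end{proof}

\begin{corollary}\label{cor:nocross}
Let $Q$ be the standard maximal parabolic subgroup of $M$ that cuts a block $B$ into $B'$ and $B''$, in this order. Let $\rho^M_Q$ be the half-sum of the roots of its unipotent radical $N_Q$. If $\mu\in\ga_Q^*$ and $\mu+\rho_Q^M$ is an eigenvalue of $\ga_Q$ on $\sigma/\gn_Q\sigma$, then $\mu_{B'}>0$ or $\mu_{B''}<0$.
\end{corollary}

\begin{proof}
Let $\nu$ be as in the lemma. We use the standard bound on the exponents of a subquotient of an induced representation: if the roots of $\gn_Q$ are $\geq0$ on $Y\in\ga_Q$, then
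\[
\mu(Y)\geq\min_w(w\nu)(Y),
\]
where $w$ runs over the restricted Weyl group of $\gm$. Indeed, $\mu$ is the restriction of an exponent of $\sigma$ along a minimal real parabolic subgroup, such an exponent dominates a leading exponent of the matrix coefficients \cite[\S6]{HS}, and the matrix coefficients are bounded by the spherical function of parameter $\nu$ \cite[7.14, 7.15]{Kn}.

By \ref{ss:structure}(c), each $w$ permutes the $\gamma_a^\vee$ with $a\in I_B$. So all the $(w\nu)(\gamma_a^\vee)$ with $a\in I_B$ are nonzero and have the sign of $s_B$. If $s_B>0$, take $Y=\eps_{B'}$; this gives $\mu_{B'}>0$. If $s_B<0$, take $Y=-\eps_{B''}$; this gives $\mu_{B''}<0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exchange}}\label{ss:exchange}

Suppose that $(Q',\mu')$ is not a cuspidal exponent of $f$. Let $R\supset Q$ be the standard parabolic subgroup obtained by merging $B'$ and $B''$, and put $M=M_R$. For $g$ in a maximal compact subgroup of $L(\A)$, the function
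\[
\varphi(m)=e^{-\rho_R}(m)\,f_R(mg)
\]
is an automorphic form on $M$. Its infinitesimal characters are $G$-regular. Its cuspidal exponents, with the usual normalization for $M$, are among those of $f$. By the Iwasawa decomposition, we can choose $g$ so that $(Q\cap M,\mu)$ is one of them.

Replace $\varphi$ by its component along a cuspidal support of $M$ that contributes this exponent. Since $Q\cap M$ is a maximal parabolic subgroup of $M$, the only cuspidal exponents allowed by that support are $(Q\cap M,\mu)$ and $(Q'\cap M,\mu')$. The second does not occur, by assumption. The translates of $\varphi$ by the centre of $M(\A)$ span a finite-dimensional space, and we replace $\varphi$ by an eigenvector in it.

Now $\varphi$ is nonzero, has a central character, and has $(Q\cap M,\mu)$ as its only cuspidal exponent. Let $s$ be the restriction of $\mu$ to $\ga_M$. As $\mu_{B'}<\mu_{B''}$, the difference $\mu-s$ is a negative multiple of the simple root of $Q\cap M$. By Langlands's criterion \cite[I.4.11]{MW2}, $e^{-s}\varphi$ and its derivatives are square integrable modulo the centre. So an irreducible submodule $\sigma$ of the $(\gm,K_M)$-module generated by $\varphi$ satisfies the hypotheses of Lemma \ref{lem:unitary}.

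Every nonzero $v\in\sigma$ has a cuspidal exponent, which must be $(Q\cap M,\mu)$. Since $M(\R)=(Q\cap M)(\R)K_M$, there is a point $y\in(Q\cap M)(\R)\times M(\A_f)$ such that the linear form $v\mapsto v_{Q\cap M,\mu}(y)$ is nonzero on $\sigma$. This form vanishes on $\gn_{Q\cap M}\sigma$, and it is a generalized eigenvector of $\ga_Q$ with eigenvalue $\mu+\rho^M_{Q\cap M}$. By Corollary \ref{cor:nocross}, $\mu_{B'}>0$ or $\mu_{B''}<0$. This is a contradiction. \qed

\section{Cohomology sheaves of the intersection complex}

\subsection{Stalks}

Through \eqref{eq:stalk}, the excess defines a grading
\[
(R^mj_*\V)_x=\bigoplus_{\delta\geq0}(R^mj_*\V)_{x,\delta}.
\]
At a point of $X$ we put everything in degree $\delta=0$. Exponents are invariant under rational conjugation. So the grading does not depend on the way we moved $x$ to $F_k$, and it is respected by conjugation by $G^{\rm ad}(\Q)\cap G^{\rm ad}(\R)^0$.

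\begin{proposition}\label{prop:stalks}
For $b\geq0$, the map $\Hc^m(\W_b)_x\to(R^mj_*\V)_x$ is injective, with image $\bigoplus_{\delta\leq b}(R^mj_*\V)_{x,\delta}$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:ghmn} and Theorem \ref{th:FN}, this map is the direct sum of the maps $h^*(\Ac^{\leq b})\to h^*(\Ac)$ attached to the constituents $E$ of $H^*(\gn_k,V)$. Apply Theorem \ref{th:signs} and \eqref{eq:grading}.
\end{proof}

\subsection{Gluing the strata}\label{ss:glue}

\begin{theorem}\label{th:sheaves}
There is a finite decomposition $R^mj_*\V=\bigoplus_{\delta\geq0}\Rc^m_\delta$ of sheaves on $X^*$ which induces the above grading on each stalk. For every $b\geq0$, the natural morphism is an isomorphism
\[
\Hc^m(\W_b)\xrightarrow{\ \sim\ }\bigoplus_{\delta\leq b}\Rc^m_\delta .
\]
In particular, $\Hc^m(IC(\V))=\Rc^m_0$.
\end{theorem}

\begin{proof}
In view of Proposition \ref{prop:stalks}, it suffices to show that the map from the stalk at $x$ to the stalk at a nearby point $x'$ preserves the grading. After a conjugation, $x$ and $x'$ come from $F_k$ and $F_{k'}$ with $k'\leq k$. (If $x'\in X$, we take $k'=0$, $L_0=N_0=1$ and $G^h_0=G$.) The map is then the restriction
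\[
H^m(\Gamma\cap L_kN_k,V)\longrightarrow H^m(\Gamma\cap L_{k'}N_{k'},V).
\]
We may assume that $k'<k$, and we may shrink $\Gamma$.

Let $Q=L_k\cap P_{k'}$. Its Levi subgroup is an almost direct product $L_{k'}L''$ with $L''\subset G^h_{k'}$. Put $N''=N_k\cap G^h_{k'}$. Then $QN_k=L_{k'}L''N''N_{k'}$. Write $H^*(\gn_{k'},V)=\bigoplus E'\otimes V'$, with $E'$ and $V'$ irreducible representations of $L_{k'}$ and $G^h_{k'}$. The restriction factors through
\[
\bigoplus H^*(\Gamma',E')\otimes H^*(\Gamma'',H^*(\gn'',V')),
\]
where $\Gamma'$ and $\Gamma''$ are congruence subgroups of $L_{k'}$ and $L''$.

On automorphic forms, the first step of this factorization is the constant term along $Q$, followed by pullback to $L_{k'}\times L''$. So it sends the part of excess $\delta$ into the sum of the tensor products of parts of excess $\delta'$ and $\delta''$ with $\delta'+\delta''=\delta$. Here $\delta''$ is defined from the coordinates $\mu_{k'+1},\dots,\mu_k$.

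The second step kills all of the second tensor factor except $H^0(\Gamma'',H^0(\gn'',V'))\subset V'$. It remains to see that this space has excess $\delta''=0$. A vector $v$ in it is fixed by $N''$ and by all unipotent $\Q$-subgroups of $L''$. Hence it is fixed by the unipotent radical of the standard minimal parabolic $\Q$-subgroup of $G^h_{k'}$. So $\ga\cap\gf^h_{k'}$ acts on $v$ by the restriction $\lambda'$ of the highest weight of $V'$. The class of $v$ is represented by the function $g\mapsto g^{-1}v$, whose exponent is $-\lambda'-\rho$. All its coordinates are negative, because $\lambda'(\eps_u)\geq0$ and $\rho(\eps_u)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We may assume that $V$ is irreducible. Let $G_1,\dots,G_t$ be the almost $\Q$-simple factors of $G$. The product of the $\Gamma\cap G_u(\R)^0$ is normal of finite index in $\Gamma$. It defines a Galois covering of $X$ that is a product, and its Baily--Borel compactification is the product of those of the factors. There $IC(\V)$ and $Rj_*\V$ are external tensor products. Anisotropic factors have no boundary, so the assertion for the covering follows from Theorem \ref{th:sheaves} and the K\"unneth formula. The covering group acts on each factor by rational conjugations, hence preserves the decomposition. Push forward to $X^*$ and take invariants.
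\end{proof}

\begin{remarks}
(1) The morphism of complexes $IC(\V)\to Rj_*\V$ on $X^*$ has no left inverse unless it is an isomorphism, because $\mathrm{End}(Rj_*\V)=\mathrm{End}(\V)$. So one must pass to cohomology sheaves, or to a stratum, to obtain a splitting.

(2) Injectivity fails for other compactifications. At the vertex of the toric variety $xy=zw$, the stalk of $\Hc^2(IC)$ is nonzero of weight $2$, while the second direct image of the constant sheaf on the torus has weight $4$.

(3) Injectivity can be checked on complex points. So it holds for the $\ell$-adic sheaves on the canonical model of every Shimura variety of neat level.
\end{remarks}

\section{Siegel varieties}

We return to the notation of Theorem \ref{th1}. The varieties, their strata and the isomorphism \eqref{eq:pink} come from $\Z[1/n\ell]$ (\cite{FC}, \cite[1.3 and 2.2.1]{M1}). The group $\GSp_{2d}(\widehat\Z)$ permutes the strata of genus $r$ transitively, so we may take for $S_r$ the standard one. The previous parts apply to the complex connected components, with $G=\Sp_{2d}$, $L=\GL_k$ and $\Gamma_L=\Gamma_k(n)$. The character $e^{\rho_L}$ of \ref{ss:exponents} is $|\det|^\kappa$, where
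\[
\kappa=(d+r+1)/2 .
\]

\subsection{Hecke eigenvalues}\label{ss:hecke}

We let the spherical Hecke algebra of $\GL_k(\Q_q)$ act on cohomology by right translation on automorphic forms. Since $q\equiv1\pmod n$, it preserves each connected component at level $n$, and it acts on $H^m$ by double cosets of $\Gamma_k(n)$ in $\GL_k(\Q)$. The Satake parameters of the normalized induction of unramified characters $\chi_1,\dots,\chi_k$ are the $\chi_u(q)$. Let $H^m_-$ be the sum of the generalized eigenspaces that are not in $H^m_+$.

\begin{proposition}\label{prop:hecke}
The space $H^m_+$ is the part of excess $0$ of $H^m\otimes\C$, and $H^m_-$ is the sum of the parts of positive excess. Both are defined over $\Q$.
\end{proposition}

\begin{proof}
Consider a cuspidal support that occurs in $\Ac$ and is unramified at $q$. If $\mu$ is its exponent, it consists of representations $\pi_B\otimes|\det|^{\mu_B+\kappa}$, with $\pi_B$ unitary cuspidal on $\GL_{|B|}$. On the forms with this support the Hecke algebra has a single generalized eigenvalue. Its Satake parameters are the numbers $z=q^{-\mu_B-\kappa}z'$, where $B$ runs over the blocks and $z'$ over the Satake parameters of $\pi_B$. By Jacquet and Shalika \cite[2.5]{JS},
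\[
q^{-1/2}<|z'|<q^{1/2}.
\]

The infinitesimal character of $\pi_B\otimes|\det|^{\mu_B}$ is a set of integers, no two of which have sum zero, and none of which is zero, by $G$-regularity. As $\pi_B$ is unitary, this set is symmetric about $\mu_B$. So $2\mu_B$ is a nonzero integer. It follows that $|z|>q^{-\kappa}$ if $\mu_B<0$, and that $|z|<q^{-\kappa}$ if $\mu_B>0$. This proves the first assertion.

By Proposition \ref{prop:stalks}, $H^m_+$ is the image of a stalk of the intersection complex, so it is defined over $\Q$. The Hecke operators are defined over $\Q$, so the sum of the remaining generalized eigenspaces is too.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

We first work in characteristic zero, and fix an embedding of $\Q_\ell$ in $\C$.

\begin{lemma}\label{lem:compare}
At each complex point $x$ of $S_r$, Pink's isomorphism $i^*R^mj_*\F V\simeq\F(H^m)$ sends the stalks of $\Rc^m_0$ and $\bigoplus_{\delta>0}\Rc^m_\delta$ onto those of $\F(H^m_+)$ and $\F(H^m_-)$.
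\end{lemma}

\begin{proof}
Represent $x$ by a pair $(y,h)$, with $y$ in the boundary component and $h\in\GSp_{2r}(\widehat\Z)$. This pair defines compatible points $x_{n'}$ at all levels $n'$ divisible by $n$. The group $\GL_k(\Q)$ fixes $y$ and commutes with $h$, so its Hecke action fixes the system $(x_{n'})$. It therefore acts on the direct limit of the stalks of $R^mj_*\F V$ at the $x_{n'}$.

Both \eqref{eq:stalk} and Pink's isomorphism identify this limit with
\[
\widetilde H^m=\varinjlim_{n'}\ \bigoplus_{u+v=m}H^u(\Gamma_k(n'),H^v(\gn,V))\otimes\Q_\ell .
\]
Both identifications are equivariant for $\GL_k(\Q)$. For the first this is the functoriality of group cohomology, and for the second it is \cite[4.8.5]{P} (see also \cite[2.2.3]{M1}). So they differ by an automorphism of $\widetilde H^m$ that commutes with $\GL_k(\Q)$. Such an automorphism preserves the space $H^m\otimes\Q_\ell$ of $\Gamma_k(n)$-invariants and commutes with the double cosets. Hence it preserves $H^m_+$ and $H^m_-$. We conclude by Proposition \ref{prop:hecke}.
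\end{proof}

By Theorem \ref{th:sheaves}, the lemma and the comparison theorem \cite[6.1]{BBD}, we have a decomposition of $\ell$-adic sheaves over $\C$,
\begin{equation}\label{eq:split}
R^mj_*\F V=\Hc^m(IC_V)\oplus\mathcal C^m,
\end{equation}
whose restriction to each boundary stratum is $\F(H^m_+)\oplus\F(H^m_-)$. A subsheaf is determined by its restrictions to the strata, so \eqref{eq:split} is defined over $\Q$.

We now reduce modulo $p$. Let $R\Psi$ denote nearby cycles over $\Z_p$. The toroidal compactifications of \cite{FC} are smooth, their boundary is a relative normal crossing divisor, and the sheaves $\F V$ are tame along it by Abhyankar's lemma. By \cite[XIII 2.1.11]{SGA7}, duality and proper base change, $R\Psi$ sends $j_!\F V$ and $Rj_*\F V$ to the complexes of the same name on the special fibre (see also \cite{LS}). Since $R\Psi$ is exact for the perverse t-structure \cite[4.5]{Il}, it sends the morphism $IC_V\to Rj_*\F V$ to the morphism of the same name.

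Let $i':S'\to S^*$ be any stratum, possibly the open one, and $\F V'$ an automorphic sheaf on $S'$. The morphism $i'$ extends to a finite morphism from the Baily--Borel compactification of $S'$ \cite[1.3]{M1}. By the previous paragraph applied to $S'$,
\[
R\Psi(i'_!\F V')=i'_!\F V' .
\]
So $R\Psi(i'_!\F V')$ is a sheaf, and the base change morphism $i^*R\Psi\to R\Psi\,i^*$ is an isomorphism on $i'_!\F V'$.

Each of the three sheaves in \eqref{eq:split} is a successive extension of sheaves of the form $i'_!\F V'$. Hence, on $IC_V$, on $Rj_*\F V$ and on $\mathcal C^m$, the functor $R\Psi$ commutes with $i^*$ and with taking cohomology sheaves. Applying it to \eqref{eq:split}, we obtain the same decomposition over $\overline{\mathbb F}_p$, with the same restrictions to the strata. As before, it descends to $\mathbb F_p$.

Finally, consider over $\mathbb F_p$ the composite
\[
i^*IC_V\longrightarrow i^*Rj_*\F V\simeq\bigoplus_m\F(H^m)[-m]\longrightarrow\bigoplus_m\F(H^m_+)[-m],
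\]
where the last arrow is the projection along the $H^m_-$. It is an isomorphism on every cohomology sheaf, hence an isomorphism. Together with Proposition \ref{prop:hecke}, this proves Theorem \ref{th1}. \qed

\subsection{Regular weights}

Let $V$ be irreducible, with highest weight $(\lambda_1,\dots,\lambda_d)$ on $\Sp_{2d}$, and put $a_u=\lambda_u+d+1-u$. Let $T$ run over the $k$-element subsets of $\{\pm a_1,\dots,\pm a_d\}$ such that $T\cap-T=\emptyset$. Let $T^c$ be the complement of $T\cup-T$. By Kostant's theorem,
\[
H^*(\gn,V)=\bigoplus_TE_T\otimes V_T\,[-l(T)].
\]
Here $E_T$ is the irreducible representation of $\GL_k$ with infinitesimal character $T-\kappa$, $V_T$ is an irreducible representation of $\GSp_{2r}$, and
\[
l(T)=\#\{(u,v)\in T^2:u\leq v,\ u+v<0\}+\#\{(u,v)\in T\times T^c:u+v<0\}.
\]

Let $B$ be a finite set of integers. Let $C_B(t)$ be the Poincar\'e polynomial of the cuspidal cohomology of $\Gamma_{|B|}(n)$, with coefficients in the irreducible representation of $\SL_{|B|}$ whose infinitesimal character is $B$ up to translation. It vanishes unless $B$ is symmetric about its mean. We have $C_{\{u\}}=1$, and $C_{\{u,v\}}=c(|u-v|)\,t$, where $c(w)$ is twice the dimension of the space of cusp forms of weight $w+1$ for $\Gamma_2(n)$.

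Given a partition $\Bc$ of $T$, number its parts $B_1,\dots,B_h$ by increasing mean, breaking ties arbitrarily, and put $k_u=|B_u|$. Let $\iota(\Bc)$ be the number of pairs $y<y'$ with $y$ in an earlier part than $y'$. Put
\[
N(\Bc)=N_{k_1,\dots,k_h}=\frac{2^{1-h}\,|\SL_k(\Z/n)|}{n^{\sum_{u<v}k_uk_v}\prod_u|\SL_{k_u}(\Z/n)|}.
\]
This is the number of $\Gamma_k(n)$-conjugacy classes of parabolic subgroups of type $(k_1,\dots,k_h)$, because $\GL_k(\Z)$ acts transitively on the rational flags of that type.

\begin{corollary}\label{cor:regular}
Assume that $\lambda_1>\dots>\lambda_d\geq0$. Then
\[
i^*IC_V\simeq\bigoplus_T\bigoplus_m\F(V_T)^{\oplus b_{T,m}}[-m],
\]
where
\[
\sum_mb_{T,m}t^m=t^{l(T)}\sum_{\Bc}N(\Bc)\,t^{\iota(\Bc)}\prod_{B\in\Bc}C_B(t)
\]
and $\Bc$ runs over the partitions of $T$ all of whose parts have positive mean.
\end{corollary}

\begin{proof}
We use the known description of cohomology in regular weight (\cite{Sch}, \cite[Theorem 19]{Fr}), in the following form. Take $E=E_T$. The infinitesimal characters of a cuspidal support that occurs in $\Ac$ define a partition $\Bc$ of $T$. The exponent on the block attached to a part is minus the mean of that part.

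The set $T$ does not contain two consecutive integers. By \cite{MW1}, no Levi subgroup of $\GL_k$ has a noncuspidal discrete representation with this support. So Franke's filtration \cite[Theorem 14]{Fr} of the forms with this support has only one step. The cuspidal factors are pairwise distinct, since their infinitesimal characters are disjoint. Hence that step is induced from their tensor product, twisted by the polynomials on $\ga_Q/\R\varpi_k$, where $Q$ is chosen so that the exponent is dominant. This is the order $B_1,\dots,B_h$.

By \cite[III.3.3]{BW} and the Poincar\'e lemma for polynomials, its cohomology is induced from the cuspidal cohomology of $M_Q$, shifted by the length $\iota(\Bc)$ of the relevant Kostant representative. Summing over the supports with given $\Bc$, we obtain a direct factor of $H^*(\Gamma_k(n),E_T)$ with Poincar\'e polynomial $N(\Bc)t^{\iota(\Bc)}\prod_BC_B(t)$. Its excess is $0$ exactly when all the means are positive. Apply Proposition \ref{prop:hecke} and Theorem \ref{th1}.
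\end{proof}

\begin{example}
Take $d=3$ and $r=0$, with $\lambda$ as in the corollary. Assume that $2a_2\neq a_1\pm a_3$ and $2a_3\neq a_1-a_2$, so that no cusp form on $\GL_3$ occurs. Only the sets $\{a_1,a_2,a_3\}$, $\{a_1,a_2,-a_3\}$ and $\{a_1,-a_2,a_3\}$ contribute. The Poincar\'e polynomial of the stalk of $IC_V$ at a zero-dimensional cusp is
\begin{multline*}
N_{2,1}\,c(a_1-a_3)\,t^2
+\Big(N_{1,1,1}+N_{2,1}\big(c(a_1-a_2)+c(a_2-a_3)+c(a_1+a_3)\big)\Big)t^3\\
+N_{2,1}\big(c(a_2+a_3)+c(a_1+a_2)\big)t^4 .
\end{multline*}
\end{example}

\begin{thebibliography}{GHMN}

\bibitem[AMRT]{AMRT} A. Ash, D. Mumford, M. Rapoport, Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge, 2010.

\bibitem[BB]{BB} W. Baily, A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

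\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fr]{Fr} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).

\bibitem[FS]{FS} J. Franke, J. Schwermer, \emph{A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. 311 (1998).

\bibitem[GHM]{GHM} M. Goresky, G. Harder, R. MacPherson, \emph{Weighted cohomology}, Invent. Math. 116 (1994).

\bibitem[GHMN]{GHMN} M. Goresky, G. Harder, R. MacPherson, A. Nair, \emph{Local intersection cohomology of Baily--Borel compactifications}, Compositio Math. 134 (2002).

\bibitem[HS]{HS} H. Hecht, W. Schmid, \emph{Characters, asymptotics and $\mathfrak n$-homology of Harish-Chandra modules}, Acta Math. 151 (1983).

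\bibitem[Il]{Il} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).

\bibitem[JS]{JS} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).

\bibitem[Kn]{Kn} A. Knapp, \emph{Representation theory of semisimple groups}, Princeton, 1986.

\bibitem[LS]{LS} K.-W. Lan, B. Stroh, \emph{Nearby cycles of automorphic \'etale sheaves, II}, in \emph{Cohomology of arithmetic groups}, Springer, 2018.

\bibitem[LiS]{LiS} J.-S. Li, J. Schwermer, \emph{On the Eisenstein cohomology of arithmetic groups}, Duke Math. J. 123 (2004).

\bibitem[Lo]{Lo} E. Looijenga, \emph{$L^2$-cohomology of locally symmetric varieties}, Compositio Math. 67 (1988).

\bibitem[LR]{LR} E. Looijenga, M. Rapoport, \emph{Weights in the local cohomology of a Baily--Borel compactification}, Proc. Sympos. Pure Math. 53 (1991).

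\bibitem[MW1]{MW1} C. M\oe glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[MW2]{MW2} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge, 1995.

\bibitem[M1]{M1} S. Morel, \emph{Complexes pond\'er\'es sur les compactifications de Baily--Borel : le cas des vari\'et\'es de Siegel}, J. Amer. Math. Soc. 21 (2008). Numbering as in arXiv:1806.09909.

\bibitem[M2]{M2} S. Morel, \emph{On the cohomology of certain noncompact Shimura varieties}, Ann. of Math. Studies 173, 2010.

\bibitem[N]{N} A. Nair, \emph{Weighted cohomology of arithmetic groups}, Ann. of Math. 150 (1999).

\bibitem[Ni]{Ni} M. Ni, \emph{Weighted cohomology, Hodge theory and intersection cohomology of Shimura varieties}, arXiv:2603.24464.

\bibitem[P]{P} R. Pink, \emph{On $\ell$-adic sheaves on Shimura varieties and their higher direct images in the Baily--Borel compactification}, Math. Ann. 292 (1992).

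\bibitem[SR]{SR} S. Salamanca-Riba, \emph{On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case}, Duke Math. J. 96 (1999).

\bibitem[Sch]{Sch} J. Schwermer, \emph{Eisenstein series and cohomology of arithmetic groups: the generic case}, Invent. Math. 116 (1994).

\bibitem[SGA7]{SGA7} P. Deligne, N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, 1973.

\bibitem[Su]{Su} M. Sugiura, \emph{Conjugate classes of Cartan subalgebras in real semisimple Lie algebras}, J. Math. Soc. Japan 11 (1959).

\bibitem[VZ]{VZ} D. Vogan, G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).

\bibitem[W]{W} P. Wu, \emph{Arithmetic compactifications of integral models of Shimura varieties of abelian type}, arXiv:2505.09135.

\bibitem[Z]{Z} Y. Zhu, \emph{The stabilization of the Frobenius--Hecke traces on the intersection cohomology of orthogonal Shimura varieties}, arXiv:1801.09404.

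\end{thebibliography}

\end{document}
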